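\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title[Systems determined by a marginal]{Ergodic systems determined by a finite-dimensional marginal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which ergodic $\Z^d$-systems are isomorphic to a measure on $\{0,1\}^{\Z^d}$ that is the only shift-invariant extension of one of its finite marginals. Such measures give extreme points of the set $\I_n$ of marginals, and they include the measures of uniquely ergodic shifts of finite type. For $d=1$ they are periodic. For $d\ge2$ we prove theorems of Jewett--Krieger type, in which a system is obtained up to isomorphism and not only as a factor. The product $\Z^2$-action of two aperiodic ergodic transformations occurs if and only if both have finite entropy. Every system whose action and Rokhlin towers can be evaluated by small circuits occurs, and if the data are computable it occurs as a uniquely ergodic shift of finite type. As applications, we determine the possible discrete spectra for $d=2$, and for every $d\ge 2$ we obtain a uniquely ergodic shift of finite type that is mixing of all orders and has countable Lebesgue spectrum.
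\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a finite alphabet and let $\Z^d$ act on $\Omega=\Sigma^{\Z^d}$ by $(\Theta^ux)_v=x_{u+v}$. We write $\I$ for the set of invariant probability measures, $\pi_n\mu$ for the marginal of $\mu$ on $\Lambda_n=\{-n,\dots,n\}^d$, and $\I_n=\pi_n\I$.

The extreme points of $\I$ are the ergodic measures. Chazottes, Gambaudo, Hochman and Ugalde \cite{CGHU} looked for a dynamical interpretation of the extreme points of $\I_n$. They showed that for $d=1$ all of them come from periodic orbits. For $d\ge2$ every uniquely ergodic shift of finite type (SFT) gives one, and there are uncountably many others, which were left undescribed. Later work on $\I_n$ \cite{GKLS,WN} has concentrated on its geometry and on decision problems. Here we ask what dynamics its extreme points can carry.

Call an ergodic $\mu\in\I$ \emph{locally determined} if, for some $n$, no other element of $\I$ has marginal $\pi_n\mu$. Then $\pi_n\mu$ is an extreme point of $\I_n$. Conversely, if an extreme point has only one invariant extension, that extension is ergodic. The measure of a uniquely ergodic SFT is locally determined. It is also the unique ground state of the finite-range interaction that counts forbidden patterns.

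By a \emph{system} we mean an ergodic measure-preserving action of $\Z^d$ on a standard probability space. A system is \emph{realized by a marginal} if it is isomorphic to a locally determined measure on $\{0,1\}^{\Z^d}$. It is \emph{realized by an SFT} if it is isomorphic to a uniquely ergodic SFT in $\{0,1\}^{\Z^d}$.

The Jewett--Krieger theorem \cite{Jewett,Krieger,Weiss} says that every free system has a uniquely ergodic model. When the model must be specified by finitely many numbers there is an obstruction, similar to the complexity bound for tilings in \cite{DLS}.

\begin{prop}\label{prop:obstruction}
Let $\mu$ be locally determined by $\pi_n\mu$. For a box $B$, let $\partial B$ be the set of sites of $B$ within distance $2n$ of its complement. Two patterns on $B$ that have positive measure and agree on $\partial B$ are equal. Each such pattern can be computed from its restriction to $\partial B$ and $O(\log|B|)$ further bits.
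\end{prop}

Thus patterns of side $N$ have descriptions of length $O(N^{d-1})$, which is much more restrictive than zero entropy.

In the other direction, the systems known to be realized are of special kinds, such as substitution systems \cite{Mozes89,BR} and certain toral rotations with algebraic parameters \cite{Robinson,Labbe}. The general simulation theorems \cite{Hochman,AS,DRS,DR,BCR} give a system only as a factor of an SFT, or of a subaction of one. The SFT also carries a hierarchical skeleton, typically an odometer, and this changes the spectrum and rules out mixing. Our results remove this extension. The first is an exact characterization.

\begin{thm}\label{thm:product}
Let $T_1,T_2$ be aperiodic ergodic automorphisms. The $\Z^2$-action $(i,j)\mapsto T_1^i\times T_2^j$ is realized by a marginal if and only if $T_1$ and $T_2$ have finite entropy. If both are uniquely ergodic effective subshifts, it is realized by an SFT.
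\end{thm}

Here a subshift is effective if it is defined by a recursively enumerable list of forbidden words. The theorem shows that every aperiodic ergodic transformation of finite entropy occurs as the ergodic components of the horizontal shift over some extreme point of some $\I_n$.

For general actions we need a definition. Put
\[
L_k=2^{2^k},\qquad\text{so that } L_{k+1}=L_k^2 .
\]
For $u\in\Z^d$ let $|u|$ be the sup norm. The \emph{size} of a Boolean circuit is the length of its description. A system $(Y,\nu,T)$ is \emph{efficient} if there are measurable maps $\kappa_k:Y\to\{0,1\}^{n_k}$ and circuits $F_k,\Phi_k$ with the following properties. The numbers $n_k$ and the sizes of the circuits are $L_k^{o(1)}$. For almost every $y$, all large $k$ and all $|u|,|v|\le L_{k+1}$,
\begin{align}
F_k(\kappa_{k+1}(T^uy),v)&=\kappa_k(T^{u+v}y),\label{eq:E1}\\
\Phi_k(\kappa_{k+1}(T^uy))&=\Phi_k(\kappa_{k+1}(y))+u\quad\text{in }(\Z/L_k\Z)^d.\label{eq:E2}
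\end{align}
Finally, on a set of full measure, $\kappa_k(y)=\kappa_k(y')$ for all large $k$ implies $y=y'$.

One should think of $\kappa_k(y)$ as a short approximate description of $y$. By \eqref{eq:E1} the action can be evaluated on descriptions, and by \eqref{eq:E2} they locate $y$ in a Rokhlin tower. The system is \emph{computably efficient} if the circuits and the real numbers $\nu(\kappa_k=a)$ can be computed from $k$ and $a$, with no bound on the running time.

\begin{thm}\label{thm:efficient}
Let $d\ge2$. Every efficient system is realized by a marginal, and every computably efficient system is realized by an SFT.
\end{thm}

We give two applications, at opposite ends of the scale of order.

\begin{thm}\label{thm:discrete}
Let $d\ge2$ and let $\Gamma$ be a countable dense subgroup of $\R^d/\Z^d$. The system with discrete spectrum $\Gamma$ is realized by a marginal. It is realized by an SFT if $\Gamma$ is generated by finitely many computable vectors. For $d=2$, a system with discrete spectrum is realized by a marginal if and only if its group of eigenvalues is finite or dense.
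\end{thm}

Berend and Radin \cite{BR} asked how chaotic a uniquely ergodic SFT can be, and gave examples with no discrete spectrum. Radin \cite{Radin} obtained mixing ground states from interactions of infinite range, and Mozes \cite{Mozes92a} constructed a mixing tiling system of zero entropy. To our knowledge, no uniquely ergodic SFT was known to be mixing.

\begin{thm}\label{thm:mixing}
Let $d\ge2$. The action of $\Z^d$ on $SL_{d+1}(\R)/SL_{d+1}(\Z)$ by the matrices $\left(\begin{smallmatrix}I&v\\0&1\end{smallmatrix}\right)$ is realized by an SFT. Hence there is a finite-range interaction on $\{0,1\}^{\Z^d}$ whose unique ground state is mixing of all orders and has countable Lebesgue spectrum.
\end{thm}

The proofs use self-simulating tilings, a method due to G\'acs \cite{Gacs} and to Durand, Romashchenko and Shen \cite{DRS}. The new point is that the macro-tiles do not form a lattice. Each one cuts itself into smaller ones along a grid of its own choice, and we let the system to be realized make that choice. The skeleton then becomes a function of the system. All auxiliary information is confined to sets of vanishing density, so it is a function of the system too.

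We do not characterize all the realized systems. There is a gap between the descriptions of length $N^{o(1)}$ used in Theorem \ref{thm:efficient} and those of length $O(N^{d-1})$ allowed by Proposition \ref{prop:obstruction}, although Theorem \ref{thm:product} attains the latter order. We also do not claim that our SFTs are minimal.

\section{Proof of Proposition \ref{prop:obstruction}}

Let $p=\pi_n\mu$ and $K=\{t(p'-p):t\ge0,\ p'\in\I_n\}$. This is a convex cone, and $K\cap-K=\{0\}$ because $p$ is extreme. For $a\in\Sigma^B$ let $s(a)\in\Z^{\Sigma^{\Lambda_n}}$ count the patterns that $a$ shows on the translates of $\Lambda_n$ contained in $B$. Call $a'$ a \emph{rival} of $a$ if they agree on $\partial B$.

Sample a configuration from $\mu$ and, independently, a uniformly shifted grid of translates of $B$. Suppose that $\mu([a])>0$ and that $a'$ is a rival of $a$. In each grid box that shows $a$, replace it by $a'$ with probability $1/2$, independently. The resulting invariant measure has marginal
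\begin{equation}\label{eq:replace}
p+\frac{\mu([a])}{2|B|}\,(s(a')-s(a)).
\end{equation}
So $s(a')-s(a)\in K$. In particular, rivals that both have positive measure have the same $s$.

Now replace the pattern in every grid box by its lexicographically first rival of positive measure. The marginal is still $p$, so the resulting measure is $\mu$. Its entropy is at most $|\partial B|\log|\Sigma|/|B|$. As $B$ is arbitrary, $\mu$ has entropy zero.

If $a'\ne a$, the measure in \eqref{eq:replace} has positive entropy, so its marginal is not $p$. Hence $s(a')-s(a)\in K\setminus\{0\}$ for every rival $a'\ne a$ of a pattern $a$ of positive measure. This proves the first assertion.

The nonzero integer vectors $w\in K$ with entries bounded by $|B|$ form a finite set whose convex hull avoids $0$. So the inequalities $\langle\ell,w\rangle\ge1$ have a common solution $\ell$. By Cramer's rule they have a rational one described by $O(\log|B|)$ bits. The pattern $a$ is the unique minimizer of $\langle\ell,s(\cdot)\rangle$ among its rivals. $\square$

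\section{Hierarchies and shifts of finite type}

\subsection{Hierarchies}

Fix a base level $k_*\ge3$. A \emph{$k$-box} is a set $c+\prod_i[0,\ell_i)\subseteq\Z^d$ with $L_k\le\ell_i<2L_k$. Its \emph{corner} is $c$, and it is \emph{standard} if all $\ell_i=L_k$. The corners of disjoint $k$-boxes are at distance at least $L_k$.

A \emph{$k$-tile} is a $k$-box together with a \emph{phase} in $(\Z/L_{k-1}\Z)^d$ and a binary \emph{word}. Its \emph{label} consists of its side lengths, phase and word. A $(k+1)$-tile with phase $\theta$ is cut in direction $i$ at the coordinates $c_i+t$ such that
\[
t+\theta_i\equiv0\pmod{L_k},\qquad L_k\le t\le\ell_i-L_k .
\]
The pieces are $k$-boxes, called its \emph{cells}. In each direction there are between $L_k-2$ and $2L_k$ of them. The cells that do not touch the boundary of the tile are standard.

A \emph{hierarchy} is a sequence $z=(z_k)_{k\ge k_*}$, where $z_k$ is a tiling of $\Z^d$ by $k$-tiles whose boxes are the cells of the tiles of $z_{k+1}$. We use the words parent, child and descendant in the obvious sense. Hierarchies are instances of the fusion tilings of \cite{FS}.

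\begin{lem}\label{lem:deep}
Consider an invariant measure on hierarchies. Given the label of the $k$-tile containing the origin, the position of the origin in it is uniform. Almost surely, for all large $k$, the origin is at distance more than $2L_{k-1}$ from the complement of this tile.
\end{lem}

\begin{proof}
The first assertion follows from invariance. The second then fails at level $k$ with probability $O(L_{k-1}/L_k)$, and these numbers are summable.
\end{proof}

A \emph{rule} is a sequence $\omega=(C_k)_{k\ge k_*}$ of circuits. The circuit $C_k$ reads the labels and relative positions of a $k$-tile $S$, a $(k+1)$-tile $P$ and a $k$-tile $S'$. It has an input gate for each bit, so it fixes the lengths of their words. A hierarchy \emph{obeys} $\omega$ if $C_k$ accepts $(S,P,S')$ whenever $S\in z_k$, $P$ is its parent, and $S'\in z_k$ is within distance $1$ of $S$. These hierarchies form a compact $\Z^d$-space $Z_\omega$.

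A family $\W$ of rules is \emph{effectively closed} if an algorithm enumerates a list of finite sequences of circuits, and $\W$ consists of the rules with no prefix on the list. Put $Z_\W=\{(\omega,z):\omega\in\W,\ z\in Z_\omega\}$, with $\Z^d$ acting on $z$.

\begin{thm}\label{thm:simulation}
For $d\ge2$ there is $\delta>0$ with the following property. Let $\W$ be an effectively closed family of rules, in which $C_k$ has size $O(L_k^\delta)$ uniformly. Then there are an SFT $X$, a continuous equivariant map $\rho:X\to Z_\W$, and an invariant Borel set $Z'\subseteq Z_\W$, such that $Z'$ has full measure for every invariant measure and each point of $Z'$ has exactly one preimage.
\end{thm}

Consequently $\rho$ induces a bijection between invariant measures, and corresponding measures are isomorphic. The rest of this section proves the theorem. We take $\delta$ to be a negative power of $2$, to be chosen below, and put $m_k=L_k^{3\delta}$. This is an integer for large $k$.

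\subsection{Decorated tiles}

An \emph{advice} of level $k$ is a list of circuits $(C_{k_*},\dots,C_k)$. A \emph{decorated $k$-tile} is a $k$-tile with an advice of level $k$ and a \emph{memory}, which is a binary word of length $m_k$. Its label and advice form its \emph{public part}.

In a tiling by decorated $k$-tiles, the \emph{view} of $S$ is the lexicographically ordered list of the tiles whose corners are within $3L_k$ of the corner of $S$, with their positions relative to $S$. It has at most $M=7^d$ entries, and it contains every tile within distance $L_k$ of $S$.

For a $(k+1)$-tile $P$ with corner $p$, let $N(P)=p+[-8L_{k+1},8L_{k+1}]^d$. The \emph{sample points} of $P$ are the points $p+L_ki\in N(P)$ with $i\in\Z^d$, and $i$ is called the \emph{index}. Two sample points of $P$ are \emph{neighbours} if their indices are at distance $1$.

The memory of a $k$-tile $S$ is meant to encode a set of at most $19^d$ \emph{records}. A record consists of:
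\begin{itemize}
\item the public part and relative position of a $(k+1)$-tile $P$ such that $N(P)$ meets $S$;
\item for each sample point of $P$ in $S$, a \emph{work symbol} $(\sigma_0,\sigma_1,\dots,\sigma_M,\tau)$ from a fixed finite set.
\end{itemize}
Different records must have different corners. We fix an efficient format in which each set of records has at most one encoding.

\subsection{The verifier}

Fix a deterministic one-tape machine $U$ whose input is written on tracks $0,\dots,M$. It reads a program $\mathsf e$ at the start of track $0$ and runs it on the entire input with polynomial slowdown. Once it halts, it stands still.

Let $\mathsf p$ be a word that specifies $\delta$, $k_*$ and the algorithm defining $\W$. A view of level $k$ is presented to $U$ as follows. Track $j\geq1$ holds the memory of the $j$th tile, or $m_k$ zeros if there is no such tile. Track $0$ holds $\mathsf e$, $\mathsf p$, $k$, and the positions and public parts of the tiles.

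We describe a program $V$ that takes such an input. It rejects if the input has length less than $2^k$. Otherwise it checks the following conditions on the tile $S$ whose view is given.

\begin{itemize}
\item[(V1)] The memories are in the correct format. All tiles of the view have the same advice, and the advice in each record extends it. No sequence enumerated in the first $k$ steps of the algorithm for $\W$ is a prefix of this advice.
\item[(V2)] If $S$ records $P$, then every tile of the view that meets $N(P)$ records $P$, with the same public part.
\item[(V3)] Exactly one tile $P$ recorded by $S$ meets $S$. The box of $S$ is a cell of $P$, and $C_k$ accepts $(S,P,S')$ for every $S'$ within distance $1$ of $S$.
\end{itemize}

The remaining conditions are checked for each recorded $P$, with corner $p$, and each sample point $x=p+L_ki$ in $S$. When $|x-p|\le4L_{k+1}$, let $Q_1,\dots,Q_n$ be the tiles recorded by $S$ with corners within $3L_{k+1}$ of $p$, in lexicographic order. We require $n\le M$.

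\begin{itemize}
\item[(V4)] The symbol $\sigma_0$ is a bit if $0\le i_1<m_{k+1}$ and is blank otherwise. It agrees with $\sigma_0$ at the neighbours with the same $i_1$. The symbols $\sigma_1,\dots,\sigma_M$ satisfy the same conditions with $i_2$ in place of $i_1$.
\item[(V5)] Suppose $|x-p|\le4L_{k+1}$ and $0\le i_2<m_{k+1}$. Then $\sigma_j=0$ for $j>n$. For $1\le j\le n$, the bit $\sigma_j$ equals the symbol $\sigma_0$ at each sample point of $Q_j$ that is within $L_k$ of $x$ and whose index has first coordinate $i_2$.
\item[(V6)] The symbol $\tau$ is blank unless $i=(i_1,i_2,0,\dots,0)$ with $0\le i_1,i_2<L_{k-1}$. On this square it obeys the local rules for the space-time diagram of an accepting run of $U$, with time $i_1$ and tape position $i_2$. At time $0$, track $j\ge1$ holds $\sigma_j$. Track $0$ holds $\mathsf e$, $\mathsf p$, $k+1$, and the public parts of $Q_1,\dots,Q_n$ with their positions relative to $P$.
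\end{itemize}

Each condition involves only the view of $S$. The program $V$ depends only on $d$, and it runs in polynomial time. From now on $\mathsf e$ is the text of $V$. Then there is $D=D(d)\geq1$ such that $U$ decides an input of length $N\geq2$ in at most $N^D$ steps. Choose $\delta<1/(12D)$, so that
\[
m_{k+1}^D=L_k^{6D\delta}<L_{k-1}.
\]

Choose $k_0>k_*$ so large that the following hold for $k\ge k_0$. We have $m_k\ge2^k$. The word on track $0$ in (V6), which has length $O(m_k)$, is shorter than $m_{k+1}$. For rules in $\W$, any $19^d$ records fit in $m_k$ bits; this is possible because a record has length $O(L_{k+1}^\delta)=O(m_k^{2/3})$. In particular, the square in (V6) has room for the whole run of $U$.

A tiling by decorated $k$-tiles is \emph{accepted} if $V$ accepts all its views. Let $X$ be the set of tuples consisting of an accepted tiling of level $k_0$ and nested tilings $z_{k_*},\dots,z_{k_0-1}$ below it that obey the circuits of its advice. Write at each site the tiles containing it and its position in them. Only finitely many symbols occur, since advice and words are bounded in length through (V1) and (V3). All the conditions have finite range, so $X$ is an SFT.

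\subsection{From $X$ to hierarchies}

Take an accepted tiling of level $k\ge k_0$. If some tile records $P$, then by (V2) and the connectedness of $N(P)$, every tile that meets $N(P)$ records $P$. By (V3) the recorded tiles form a tiling of $\Z^d$, and the $k$-tiles are their cells. The list $Q_1,\dots,Q_n$ is the complete list of tiles in the view of $P$, because $x\in N(Q)$ for each such tile $Q$.

By (V4) the symbol $\sigma_0$ of $P$ depends only on $i_1$. It spells a word $w_P$ of length $m_{k+1}$, which we take as the memory of $P$. Similarly each $\sigma_j$ spells a word along $i_2$.

We claim that for $1\le j\le n$ this word is $w_{Q_j}$. Let $q$ be the corner of $Q_j$ and let $0\le t<m_{k+1}$. Take the sample point $x$ of $P$ with index
\[
\big(t+\lfloor(q_1-p_1)/L_k\rfloor,\ t,\ 0,\dots,0\big).
\]
It is within $4L_{k+1}$ of $p$. It is also within $L_k$ of a sample point of $Q_j$ whose index has first coordinate $t$. So (V5) gives equality of the $t$th bits.

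By (V6), $U$ accepts the view of $P$. We have thus obtained an accepted tiling of level $k+1$, by a local and equivariant operation. Iterating gives a hierarchy $z$ and an increasing sequence of advices, whose union is a rule $\omega$. By (V1), $\omega\in\W$, and by (V3), $z\in Z_\omega$. This defines $\rho$.

\subsection{From hierarchies to $X$}

Call a sample point of a $(k+1)$-tile \emph{active at level $k$} if $0\le i_1<L_{k-1}$ or $0\le i_2<L_{k-1}$. All other sample points carry blank work symbols. Let $Z'$ be the set of $(\omega,z)$ for which the distance from the origin to the points active at level $k$, divided by $L_k$, tends to infinity. This set is invariant and Borel.

For one $(k+1)$-tile, the number of sites within $L_k^{3/2}$ of its active points is $O(L_k^{3/2}L_{k+1}^{d-1})$. Corners of $(k+1)$-tiles have density at most $L_{k+1}^{-d}$. So under any invariant measure the origin is such a site with probability $O(L_k^{-1/2})$. By the Borel--Cantelli lemma, $Z'$ has full measure.

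The previous subsection gives a formula for the memory of a $k$-tile $S$ in any preimage of $(\omega,z)$. The records are those of the tiles $P\in z_{k+1}$ for which $N(P)$ meets $S$. The work symbols are given by the memories of $P$ and of the tiles in its view, and by the run of $U$ on this view. Thus the memory of $S$ is a function of $(\omega,z)$ and of the memories of the $(k+1)$-tiles with corners within $12L_{k+1}$ of its own. It is a function of $(\omega,z)$ alone if $S$ contains no point active at level $k$.

Let $(\omega,z)\in Z'$. For large $K$ no point within $100L_K$ of the origin is active at level $K$. So the formula determines the memories of the $K$-tiles with corners within $90L_K$ of the origin. By descending induction it determines those of all tiles of levels $k_0,\dots,K$ with corners within $70L_K$ of the origin. Letting $K\to\infty$ shows that there is at most one preimage.

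Conversely, use the formula to define all memories, taking for $\tau$ the first $L_{k-1}$ configurations of $U$. The definitions for different $K$ agree. Conditions (V1)--(V5) then hold everywhere. Condition (V6) holds at a $k$-tile if it contains no active point, or if $V$ accepts the views of all the $(k+1)$-tiles that it records. Descending again from level $K$, we find that all views within $50L_K$ of the origin are accepted. So a preimage exists, and Theorem \ref{thm:simulation} is proved. $\square$

\section{Extreme points arising from hierarchies}

\begin{thm}\label{thm:realize}
Let $d\ge2$ and let $\omega_0$ be a rule whose circuits have size $L_k^{o(1)}$. If $Z_{\omega_0}$ is uniquely ergodic, it is realized by a marginal. If in addition $\omega_0$ is computable, it is realized by an SFT.
\end{thm}

\begin{proof}
We first allow any finite alphabet. If $\omega_0$ is computable, apply Theorem \ref{thm:simulation} to $\{\omega_0\}$. In general we store the rule in two frequencies. The idea of controlling frequencies by an SFT comes from \cite{HM}.

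\emph{Quotas.} Let $\alpha$ be a real number in $[0,1]$, and let $\alpha_k$ be rationals with $O(2^k)$ digits and $|\alpha_k-\alpha|\le1/L_k$. For $k$ at least a large constant $k_1\geq k_*$, add to the word of each $k$-tile $S$ an integer $q(S)$ satisfying
\begin{equation}\label{eq:quota}
\big|q(S)-\alpha_k|S|\big|\le L_k^{-1/2}|S|.
\end{equation}
The quota of a $(k+1)$-tile $P$ determines those of its children as follows. Each child $S$ first receives $\lfloor\alpha_k|S|\rfloor$. Let $r$ be $q(P)$ minus the sum of these numbers. The children in the first $L_k^{3/4}$ layers in direction $1$ are called \emph{absorbing}. Number them lexicographically from $0$ to $n-1$, and give the $i$th one the additional amount $\lfloor(i+1)r/n\rfloor-\lfloor ir/n\rfloor$. The quotas of the children then sum to $q(P)$.

If $P$ satisfies \eqref{eq:quota}, then $|r|=O(L_k^{2d-1})$. Also $n$ is at least a constant times $L_k^{d-1/4}$. So the additional amounts are $O(L_k^{d-3/4})$, and the children satisfy \eqref{eq:quota} when $k_1$ is large. Since the cells of $P$ have at most $3^d$ shapes, all this can be checked by circuits of size $2^{O(k)}$.

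By compactness every hierarchy can be given quotas. Under any invariant measure, the $k$-tile containing the origin is absorbing with probability $O(L_k^{-1/4})$. So almost surely its quota is $\lfloor\alpha_k|S|\rfloor$ for all large $k$. By Lemma \ref{lem:deep} these tiles exhaust $\Z^d$, and hence they determine all quotas. Adding quotas therefore changes neither the set of invariant measures nor their isomorphism types.

Let $f$ be the quota of the $k_1$-tile with corner at the origin, or $0$ if there is no such tile. By additivity, the integral of $f$ equals the expectation of $q(S)/|S|$ for the $k$-tile $S$ containing the origin, for every $k\ge k_1$. By \eqref{eq:quota} it equals $\alpha$.

\emph{Storing the rule.} Let $\mathcal V$ be the set of all rules in which $C_k$ has size at most $cL_k^{\delta/2}$, where $c$ is an integer large enough that $\omega_0\in\mathcal V$. Write $\omega\in\mathcal V$ as a binary sequence $(\epsilon_i)_{i\geq1}$ in a self-delimiting way, and put $\alpha(\omega)=\sum\epsilon_i4^{-i}$. This map is injective. Let $\omega^+$ be $\omega$ with two systems of quotas added, one for $\alpha(\omega)$ and one for $\alpha(\omega)^2$. Call the corresponding functions $f$ and $g$.

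Each circuit of $\omega^+$ can be computed from finitely many circuits of $\omega$, and $\mathcal V$ allows finitely many choices at each level. So $\W=\{\omega^+:\omega\in\mathcal V\}$ is effectively closed. Let $X$ be given by Theorem \ref{thm:simulation}. Then $f$ and $g$ are local functions on $X$. Every ergodic measure on $X$ lies over a single rule $\omega^+$, and gives
\[
\int\big(g-2\alpha(\omega_0)f\big)=\big(\alpha(\omega)-\alpha(\omega_0)\big)^2-\alpha(\omega_0)^2 .
\]
So this integral has a unique minimizer $\mu$ among the invariant measures on $X$, namely the one over $\omega_0^+$. For large $n$, any measure with marginal $\pi_n\mu$ is supported on $X$ and gives the same integral. Thus $\mu$ is locally determined, and it is isomorphic to $Z_{\omega_0}$.

\emph{Two symbols.} In both cases, Proposition \ref{prop:obstruction} shows that the patterns of positive measure on $K$-boxes can be numbered using $O(L_K^{d-1})$ bits. Requiring each $K$-box of $\rho(x)$ to carry one of these patterns defines an SFT $X'\subseteq X$ that supports the measure.

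For large $K$, recode each $K$-box as follows. Write $1$ at the offsets $e_1$ and $2e_1$ from its corner. Write its side lengths and the number of its pattern in binary on the sites whose offset has even first coordinate in $[4,L_K-2]$. Write $0$ elsewhere. Two $1$s adjacent in direction $e_1$ then identify the corners. So this is a conjugacy from $X'$ onto a subshift of $\{0,1\}^{\Z^d}$, which is therefore an SFT. Conjugacies between SFTs preserve unique ergodicity and local determination.
\end{proof}

\section{Proof of Theorem \ref{thm:product}}

A locally determined measure on $\Sigma^{\Z^2}$ has $e^{O(N+N')}$ patterns on an $N\times N'$ box, by Proposition \ref{prop:obstruction}. Hence the horizontal and vertical shifts have finite entropy, and the condition is necessary.

For sufficiency, we use Krieger's theorem \cite{Krieger}: an aperiodic ergodic automorphism of finite entropy is isomorphic to a uniquely ergodic subshift on a finite alphabet. Let $(Y,\nu,T)$ be such a model, for either $T_1$ or $T_2$.

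\subsection{A skeleton in one dimension}

By the Rokhlin lemma and approximation, there are functions $\phi_k$ with values in $\Z/L_k\Z$, depending on finitely many letters, such that
\begin{equation}\label{eq:tower}
\phi_k(T^uy)=\phi_k(y)+u\qquad(|u|\le2L_{k+1})
\end{equation}
outside a set of measure less than $2^{-k}$.

Consider one-dimensional hierarchies without words, with phase $0$ at the base level. Say that such a hierarchy is \emph{adapted} to $y$ if each $(k+1)$-interval, with left end $p$, has phase $\phi_k(T^py)$. Let $\widehat Y$ be the set of pairs consisting of $y\in Y$ and a hierarchy adapted to it. This set is compact, invariant and nonempty.

Any invariant measure on $\widehat Y$ projects to $\nu$. By \eqref{eq:tower} and Lemma \ref{lem:deep}, almost surely the $k$-interval containing $0$ is $-\phi_k(y)+[0,L_k)$ for all large $k$, where we take $0\le\phi_k<L_k$. These intervals exhaust $\Z$, and together with $y$ they determine the hierarchy. So $\widehat Y$ is uniquely ergodic and isomorphic to $Y$.

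For a sequence $y$ and a hierarchy, let $\lambda_x$ be the supremum of the levels at which $x$ is the left end of an interval, or $0$ if there is none. The \emph{$K$-report} on $x$ is $(y_x,\min(\lambda_x,K))$. A \emph{$K$-window} is the list of $K$-reports on $K$ consecutive sites. Fix an enumeration of forbidden words defining $Y$. Let $\mathcal F_K$ be the set of $K$-windows of the following two kinds:
\begin{itemize}
\item those containing one of the first $K$ forbidden words;
\item those showing a whole $(k+1)$-interval, all the letters needed to evaluate $\phi_k$ at its left end, and cuts that disagree with this value.
\end{itemize}
Points of $\widehat Y$ have no window in $\mathcal F_K$. Any other pair has a site $x$ such that the $K$-window starting at $x$ is in $\mathcal F_K$ for all large $K$. There are $K^{O(K)}=L_K^{o(1)}$ windows, so $\mathcal F_K$ can be recognized by a circuit of size $L_K^{o(1)}$.

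\subsection{The rule}

We describe the half of the rule that concerns $Y_1$ and the horizontal direction. The other half is symmetric. The way in which sites are assigned to tiles follows \cite{DRS}.

The word of a $K$-tile contains the number $h$ of rows of cells below it in its parent. It also contains a claimed $K$-report on each horizontal coordinate of the tile whose offset from the left side lies in $[3h,3h+K+1]$. At the base level it contains reports on all its horizontal coordinates. The rule requires the following.
\begin{enumerate}
\item The number $h$ is correct and unused bits are $0$. A base tile has phase $0$, and it reports level $k_*$ at its left end and level $0$ elsewhere.
\item Two $K$-tiles that share part of a horizontal side have the same horizontal projection. If $K=k_*$, they report the same letters.
\item When a $K$-tile and its parent both report on a coordinate, the reports agree, except that the parent reports level $K+1$ at its own left end.
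\item No $K$ consecutive reports of a $K$-tile form a window in $\mathcal F_K$.
\end{enumerate}
The circuits have size $L_K^{o(1)}$.

By (2), a hierarchy obeying the rule is the product of two one-dimensional hierarchies, and it carries a sequence of letters in each direction. In each column of cells of a $(K+1)$-tile, $h$ takes all values from $0$ to $L_K-3$. So each set of at most $K$ consecutive coordinates in a $K$-interval is reported on by some tile of that column. By (1), (3) and induction, all reports are true.

By (4), no $K$-window lying within a $K$-interval belongs to $\mathcal F_K$. Lemma \ref{lem:deep} now shows that, under any invariant measure, the two one-dimensional objects almost surely lie in $\widehat Y_1$ and $\widehat Y_2$. Conversely, every point of $\widehat Y_1\times\widehat Y_2$ comes from exactly one hierarchy obeying the rule.

A measure on $\widehat Y_1\times\widehat Y_2$ invariant under both generators is the product measure, because $\widehat Y_1$ and $\widehat Y_2$ are uniquely ergodic. So Theorem \ref{thm:realize} applies.

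If $Y$ is effective and uniquely ergodic, then $\nu$ is computable. Indeed, by compactness, the frequency of a word is nearly the same in all long words that avoid sufficiently many forbidden words, and one can search for a stage at which this is so. We can then find $\phi_k$ by search, and the rule is computable. $\square$

\section{Proof of Theorem \ref{thm:efficient}}

Let $(Y,\nu,T)$ be efficient. Given maps $f_k:\{0,1\}^{n_k}\to\{0,1\}^{n_k}$, which we call \emph{filters}, consider the following rule $\omega$. A $k$-tile has a word $a$ of length $n_k$ and phase $\Phi_{k-1}(a)$. If its parent has word $a'$, and its corner has offset $v$ from the corner of the parent, then
\[
a=f_k(F_k(a',v)).
\]
Thus a tile determines all its descendants. The \emph{$j$-address} of a site is the label of the $j$-tile containing it, together with its position in that tile.

\subsection{Embedding the system}

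Put $\phi_k(y)=\Phi_k(\kappa_{k+1}(y))$, regarded as a point of $[0,L_k)^d$. The \emph{ideal tile} $I_k(y)$ is the standard $k$-box with corner $-\phi_k(y)$, with word $F_k(\kappa_{k+1}(y),-\phi_k(y))$ and the corresponding phase. It contains the origin. By \eqref{eq:E1}, for almost every $y$ and large $k$, its word is $\kappa_k(T^{-\phi_k(y)}y)$.

\begin{lem}\label{lem:embed}
Suppose that for almost every $y$, the word of $I_k(y)$ is fixed by $f_k$ for all large $k$. Then there is a measurable equivariant map $y\mapsto z(y)\in Z_\omega$, injective on a set of full measure, such that $I_k(y)$ is a tile of $z(y)$ for all large $k$.
\end{lem}

\begin{proof}
Let $\partial_k$ be the set of sites of $[0,L_k)^d$ within $2L_{k-1}$ of its complement. Let $E_k$ be the set of $y$ such that $\phi_k(y)\in\partial_k$ and \eqref{eq:E2} holds at level $k$ for all $|u|\le L_{k+1}$. For any $y$, the map $u\mapsto\phi_k(T^uy)$ is injective on the set of $u\in[0,L_k)^d$ with $T^uy\in E_k$. Hence $\nu(E_k)\le|\partial_k|/L_k^d$, which is summable. So almost surely $\phi_k(y)\notin\partial_k$ for all large $k$.

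Let $k$ be large and let $c$ be the corner of $I_{k+1}(y)$. By \eqref{eq:E2}, the phase of this tile is $\Phi_k(\kappa_{k+1}(T^cy))=\phi_k(y)+c$. So it is cut at coordinates congruent to $-\phi_k(y)$. The origin is not in a boundary cell, so its cell is the box of $I_k(y)$. By \eqref{eq:E1} and the hypothesis, the word of that cell is the word of $I_k(y)$.

Thus the ideal tiles are eventually nested, each being a child of the next, and they exhaust $\Z^d$. Their descendants form a hierarchy $z(y)\in Z_\omega$.

For fixed $u$ and large $k$ we have $\phi_k(T^uy)=\phi_k(y)+u$, with no reduction modulo $L_k$. So $I_k(T^uy)$ is the translate of $I_k(y)$ by $-u$, which gives equivariance. Finally, by \eqref{eq:E1}, for large $k$ we can recover $\kappa_k(y)$ by applying $F_k$ to the word of $I_{k+1}(y)$ and the vector $-c$. This gives injectivity.
\end{proof}

\subsection{Choosing the filters}

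As in proofs of the Jewett--Krieger theorem, the filters discard words with atypical statistics. To keep the circuits small, they estimate the statistics from a fixed sample. We choose levels $k_*=j_0<j_1<j_2<\cdots$, and let $f_k$ be the identity unless $k=j_i$ with $i\geq1$. Distributions are compared in the $\ell^1$ norm.

Suppose the filters up to level $j=j_{i-1}$ have been chosen, and provisionally let all higher ones be the identity. Lemma \ref{lem:embed} gives a map $z(y)$ for this provisional rule. Let $\bar e$ be the law of the $j$-address of the origin in $z(y)$. For $k>j$, let $e_k(a)$ be the distribution of the $j$-address of a uniformly random site in the standard $k$-tile with word $a$.

We claim that $e_k$, evaluated at the word of $I_k(y)$, converges in probability to $\bar e$. Let $g$ be a bounded function of mean zero on $Y$, and let $g_N$ be its ergodic average over $\Lambda_N$. The average of $g$ over any cube of side $L_k$ containing the origin is at most, in absolute value, $3^d$ times the average of $|g_N|$ over $\Lambda_{L_k}$, plus $O(N/L_k)$. The claim therefore follows from the mean ergodic theorem.

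Fix a rational distribution $\eta_i$ within $2^{-i}$ of $\bar e$. By Hoeffding's inequality and a union bound over the $2^{n_k}$ words, there is a list of $O(n_k)$ sites of $[0,L_k)^d$ with the following property. For every word $a$, the empirical distribution $\hat e_k(a)$ of their $j$-addresses is within $2^{-i}$ of $e_k(a)$. The implied constant depends on $i$ and $j$ but not on $k$.

Call $a$ \emph{good} if $\|\hat e_k(a)-\eta_i\|\le3\cdot2^{-i}$. Let $f_k$ fix the good words and send all others to one chosen good word. Computing one $j$-address takes at most $k$ uses of the circuits $F_l,\Phi_l$ with $l<k$, one use of $f_j$, and arithmetic with $O(2^k)$ digits. So $f_k$ has a circuit of size $L_k^{o(1)}$ as $k\to\infty$ with $i$ fixed. We can therefore choose $j_i=k$ so large that
\begin{enumerate}
\item the word of $I_k(y)$ is good with probability greater than $1-2^{-i}$;
\item the circuit for $f_k$ has size at most $L_k^{1/i}$.
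\end{enumerate}
This completes the inductive step.

In the computable case we search for $k$, $\eta_i$ and a list of sites with these properties. The property of the list and condition (2) are decidable. Condition (1) is a strict inequality for a computable real, because the word of $I_k(y)$ is a function of $\kappa_{k+1}(y)$. So the search terminates, and the rule is computable.

\subsection{Unique ergodicity}

The final rule has circuits of size $L_k^{o(1)}$. By (1) and the Borel--Cantelli lemma, it satisfies the hypothesis of Lemma \ref{lem:embed}. So $Z_\omega$ carries an invariant measure isomorphic to $(Y,\nu,T)$.

Consider any invariant measure on $Z_\omega$, and let $k=j_i$. Every $k$-tile has a good word, and the one containing the origin is standard with probability $1-O(1/L_k)$. By Lemma \ref{lem:deep}, the law of the $j_{i-1}$-address of the origin is within $4\cdot2^{-i}+O(1/L_k)$ of $\eta_i$. Lower addresses are functions of this one. Letting $i\to\infty$, we see that all invariant measures give the same law to each address.

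By Lemma \ref{lem:deep} again, the addresses of the origin almost surely determine the hierarchy. So $Z_\omega$ is uniquely ergodic, and Theorem \ref{thm:realize} completes the proof. $\square$

\section{Proofs of Theorems \ref{thm:discrete} and \ref{thm:mixing}}

\subsection{Discrete spectrum}

The system with spectrum $\Gamma$ is the group $Y$ of homomorphisms $y:\Gamma\to\R/\Z$, with Haar measure $\nu$ and the action $(T^vy)(\gamma)=y(\gamma)+\langle\gamma,v\rangle$. Write $\|x\|$ for the distance from $x$ to $\Z$. We first note that for every $\gamma\in\Gamma$ and $0<\epsilon\leq1$,
\begin{equation}\label{eq:sqrt2}
\nu\big(\|y(\gamma)-\sqrt2\|<\epsilon\big)\le4\sqrt\epsilon .
\end{equation}
Indeed, $y(\gamma)$ is uniform on the circle or on a subgroup of finite order $q$. In the second case the probability is at most $2\epsilon+1/q$. It vanishes unless $\epsilon>1/(4q^2)$, because $|\sqrt2-j/q|\ge1/(4q^2)$ for all integers $j$.

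Enumerate $\Gamma$ as $\gamma_1,\gamma_2,\dots$. By density, choose $\beta_{k,i}\in\Gamma$ within $L_k^{-5}$ of $e_i/L_k$, for $1\le i\le d$. Let $\Gamma_k$ consist of the $\gamma_j$ and $\beta_{j,i}$ with $j\le k$. With $P_k=L_k^{8d}$, put
\[
\kappa_k(y)=\big(\lfloor P_k\,y(\gamma)-\sqrt2\rfloor\bmod P_k\big)_{\gamma\in\Gamma_k}.
\]
These maps separate points as required.

The circuit $F_k$ contains approximations, with $O(2^k)$ digits, to $\sqrt2$ and to the elements of $\Gamma_k$. From $\kappa_{k+1}(T^uy)$ and $v$ it computes $P_k(T^{u+v}y)(\gamma)-\sqrt2$ modulo $P_k$ with error $O(1/P_k)$, and takes the integer part. The result is correct unless this number is within $O(1/P_k)$ of an integer. Apply \eqref{eq:sqrt2} to $P_k\gamma$, and sum over $\gamma$ and $u+v$. This shows that \eqref{eq:E1} fails at level $k$ with probability $O(kL_k^{2d}P_k^{-1/2})$, which is summable.

Similarly, the $i$th coordinate of $\Phi_k(\kappa_{k+1}(y))$ is the integer part, modulo $L_k$, of an approximation to $L_k\,y(\beta_{k,i})-\sqrt2$. Replacing $y$ by $T^uy$, with $|u|\le L_{k+1}$, adds $u_i+O(L_k^{-2})$ to this number. By \eqref{eq:sqrt2}, condition \eqref{eq:E2} fails with probability $O(1/L_k)$. The circuits have size $2^{O(k)}$, so the system is efficient.

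If $\Gamma$ is generated by finitely many computable vectors, we find the $\beta_{k,i}$ by search. In this case $Y$ is a subgroup of a torus defined by finitely many integer relations. The sets $\{\kappa_k=a\}$ have null boundaries, so their measures are computable. Theorem \ref{thm:efficient} now gives the first two assertions of Theorem \ref{thm:discrete}.

Let $d=2$. If $\Gamma$ is finite, the system is realized by the orbit of the indicator function of a subgroup of finite index. If $\Gamma$ is not dense, some $v\ne0$ acts trivially. We show that a locally determined $\mu$ with this property has finite support, so that $\Gamma$ is finite.

Take $w$ independent of $v$, and a fundamental domain $F$ for $\Z v+\Z w$. Configurations of period $v$, under $\Theta^w$, form the one-dimensional full shift over $\Sigma^F$. By \cite[Theorem 2]{CGHU}, the marginal of $\mu$ on any interval of this shift is also the marginal of a finitely supported $\Theta^w$-invariant measure. Take a long interval, and average that measure over the translations in $F$. The result is finitely supported, is $\Z^2$-invariant, and has marginal $\pi_n\mu$. So it equals $\mu$. $\square$

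\subsection{The space of lattices}

Put $m=d+1$. Let $Y$ be the space of unimodular lattices in $\R^d\times\R$, with its invariant probability measure, and let $h_v(x,t)=(x+tv,t)$. The action of $SL_m(\R)$ on $Y$ is mixing of all orders \cite{Mozes92b}, and hence so is the action of $\{h_v:v\in\Z^d\}$.

The spectral type of $\{h_v:v\in\R^d\}$ on functions of mean zero has no atom at $0$. It is quasi-invariant under the block diagonal subgroup, which acts transitively on $\R^d\setminus\{0\}$. So it is Lebesgue, and the restriction to $\Z^d$ has countable Lebesgue spectrum. It remains to show that the system is computably efficient.

Lengths of lattice vectors will be Euclidean. Almost every lattice $\Delta$ has a unique Minkowski reduced basis $B(\Delta)=(b_1,\dots,b_m)$ with positive last coordinates. Here $b_i$ is a shortest vector for which $b_1,\dots,b_i$ extends to a basis. We use three standard facts.
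\begin{itemize}
\item The product of the lengths of the $b_i$ is bounded by a constant.
\item In fixed dimension, a reduced basis of a rational lattice can be found in polynomial time \cite{Helfrich}.
\item The expected number of nonzero lattice vectors in a Borel set equals its volume. Since $m\ge3$, the same holds for linearly independent pairs \cite{Siegel,Rogers}.
\end{itemize}

At level $k$ write $L=L_k$, and put
\[
R=L^{2m},\quad\gamma=R^{-2m},\quad A_k=\operatorname{diag}(\gamma,\dots,\gamma,\gamma^{-d}),\quad P_k=L^c,
\]
where $c$ is a large integer depending only on $d$. Note that $A_kh_vA_k^{-1}=h_{\gamma^mv}$. Call $\Delta$ \emph{$k$-generic} if the following hold.
\begin{itemize}
\item[(G1)] Its nonzero vectors have length at least $L^{-2}$.
\item[(G2)] The lengths of two independent vectors of length at most $R$ differ by at least $\gamma$.
\item[(G3)] For each nonzero vector $(x,t)$ of length at most $R$, we have $|t|\ge\gamma$, and the numbers $P_kx_i$, $P_kt$ and $\gamma^{-m}x_i/t$ are at distance at least $\gamma$ from $\Z$.
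\end{itemize}
By the third fact, these conditions fail with probabilities $O(L^{-2m})$, $O(R^{2m-1}\gamma)$ and $O(R^m\gamma)$ respectively. All three are $O(L^{-2m})$. There are $O(L^{2d})$ vectors $u$ with $|u|\le2L_{k+1}$. So for almost every $\Delta$ and all large $k$, all the lattices $h_u\Delta$ and $A_kh_u\Delta$ with such $u$ are $k$-generic.

For large $k$, the reduced basis of a $k$-generic lattice has vectors of length at most $R/2$, by (G1) and the first fact. Moreover,
\begin{equation}\label{eq:stable}
B(g\Delta)=gB(\Delta)\qquad\text{if $\Delta$ is $k$-generic and }\|g-I\|\le\gamma/(10R).
\end{equation}
Indeed, on vectors of length at most $R$, such a $g$ preserves the ordering by length and the sign of $t$, by (G2) and (G3). Longer vectors remain longer than $0.9R$.

Let $\kappa_k(\Delta)=\lfloor P_kB(\Delta)\rfloor$, taken entrywise, if all basis vectors have length at most $R$. Otherwise let $\kappa_k(\Delta)=0$. These maps separate points as required. Each nonzero value corresponds to a bounded set of matrices of determinant $\pm1$, defined by finitely many explicit polynomial inequalities. So the numbers $\nu(\kappa_k=a)$ are computable.

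Let $\Delta'=h_u\Delta$, with $\Delta$ typical, $k$ large and $|u|\le L_{k+1}$. The matrix $\kappa_{k+1}(\Delta')/P_{k+1}$ is a basis of a lattice $g\Delta'$ with
\[
\|g-I\|\le L^{O(1)}/P_{k+1},
\]
where the exponent does not depend on $c$. The same bound holds for the conjugates of $g$ by $A_k$ and by $h_v$, for $|v|\le L_{k+1}$. The circuits apply $h_v$ or $A_k$ to this basis and reduce it. By \eqref{eq:stable}, they obtain $B(h_v\Delta')$ and $B(A_k\Delta')$ with error $L^{O(1)}/P_{k+1}$.

Since $P_{k+1}=P_k^2$, condition (G3) shows that for large $c$ this accuracy suffices to find $\kappa_k(h_v\Delta')$ exactly. This defines $F_k$ and proves \eqref{eq:E1}. It also suffices to find
\[
\lfloor\gamma^{-m}x/t\rfloor\bmod L_k,\qquad\text{where $(x,t)$ is the first vector of }B(A_k\Delta').
\]
This defines $\Phi_k$. We have $A_k\Delta'=h_{\gamma^mu}A_k\Delta$, and \eqref{eq:stable} applies to $h_{\gamma^mu}$. So if $(x_0,t_0)$ is the first vector of $B(A_k\Delta)$, then $(x,t)=(x_0+\gamma^mt_0u,\,t_0)$. Hence $\gamma^{-m}x/t=\gamma^{-m}x_0/t_0+u$, which is \eqref{eq:E2}.

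The circuits are computable from $k$ and have size $2^{O(k)}$. Theorem \ref{thm:mixing} now follows from Theorem \ref{thm:efficient}. $\square$

\end{document}
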